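\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\Dbar}{\overline{D}}
\newcommand{\Bl}{\mathsf{B}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The HCIZ integral at arbitrary complex coupling]{A Variational Formula for the HCIZ Integral at Arbitrary Complex Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Objective}
This paper computes the large $N$ free energy of the Harish-Chandra/Itzykson-Zuber (HCIZ) integral
\[
I_N(z;a,b)=\int_{\mathrm U(N)}e^{zN\Tr AUBU^{-1}}\,\mathrm dU,\qquad A=\operatorname{diag}(a),\quad B=\operatorname{diag}(b),
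\]
for every complex coupling $z$ and for complex spectra $a,b\in\C^N$. The real case is the theorem of Guionnet and Zeitouni \cite{GZ}, and the case of small $|z|$ is the subject of Novak's paper \cite{Novak}. The remaining, oscillatory, range contains the Fourier transform of a Hermitian orbital measure at an arbitrary frequency.

Write $\mu_a$ for the empirical measure of $a$. A sequence of pairs $(a,b)$, one for each $N$, \emph{approximates} $(\mu,\nu)$ if its entries are uniformly bounded and $\mu_a\to\mu$, $\mu_b\to\nu$ weakly. At large coupling no formula can hold for all such sequences. For instance, if $a_j=b_j=j/N$ and $N$ is even, then $I_N(4\pi i;a,b)=0$ by \eqref{eq:HCIZ} below. We find the largest possible growth rate, and prove that independent random eigenvalues attain it. To state the answer we need three definitions. Throughout, $D_R$ is the open disc $|x|<R$, and $\one=(1,\dots,1)$.

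A \emph{filtration} of $\C^q$ is a function $s\colon\C^q\setminus\{0\}\to\mathbb R$, extended by $s(0)=-\infty$, such that
\[
s(cv)=s(v)\quad(c\neq0),\qquad s(v+v')\le\max(s(v),s(v')).
\]
Its sublevel sets are subspaces, and its \emph{jumps} $\lambda_1\le\dots\le\lambda_q$ are the numbers $\lambda_j=\min\{t:\dim\{s\le t\}\ge j\}$.

A \emph{field} on $\Dbar_R$ is a family of filtrations $s_x$, $x\in\Dbar_R$, such that $x\mapsto s_x(v)$ is Lipschitz, uniformly in $v\ne0$. Its energy is
\[
\Dir(s)=\frac1{4\pi}\int_{D_R}|\nabla\lambda|^2,\qquad|\nabla\lambda|^2=\sum_{j=1}^q|\nabla\lambda_j|^2.
\]

A \emph{frame} $\f$ consists of a radius $R>0$, an integer $q\ge1$, points $y_1,\dots,y_q\in\C$, and real numbers $w_1,\dots,w_q$. It determines a field $s^\f$ and a weight $W_\f$ by
\[
h_l(x)=\Re(xy_l)-w_l,\qquad s^\f_x(v)=\max_{l:\,v_l\neq0}h_l(x),\qquad W_\f(y)=\min_l\big(w_l+R|y-y_l|\big).
\]

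A compactly supported probability measure $\mu$ on $\C$ has \emph{finite energy} if $\Sigma(\mu)=\iint\log|x-x'|\,\mathrm d\mu\,\mathrm d\mu$ is finite. For two such measures, put
\begin{align}
\mathcal P_\f(\mu)&=\inf\Big\{\Dir(s)-\Dir(s^\f)+\int s_x(\one)\,\mathrm d\mu(x)\ :\ s=s^\f\text{ on }\partial D_R\Big\},\label{eq:P}\\
\Psi(\mu,\nu)&=\inf\Big\{\mathcal P_\f(\mu)+\int W_\f\,\mathrm d\nu\ :\ \f\text{ a frame},\ \operatorname{supp}\mu\subset D_R\Big\},\label{eq:Psi}\\
\Phi(\mu,\nu)&=\Psi(\mu,\nu)-\tfrac12\Sigma(\mu)-\tfrac12\Sigma(\nu)-\tfrac34.\notag
\end{align}
Let $F(0)=0$ and $F(z)=\Phi(z\mu,\nu)$, where $z\mu$ is the image of $\mu$ under multiplication by $z\ne0$. Call $\mu$ \emph{regular} if it has a density in $L^{1+\epsilon}$, for some $\epsilon>0$, with respect to area or to length on a line.

\begin{thm}\label{thm:Main}
Let $\mu,\nu$ have finite energy, and let $z\in\C$.
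\begin{enumerate}
\item Every sequence approximating $(\mu,\nu)$ satisfies
\[
\limsup_{N\to\infty}N^{-2}\log|I_N(z;a,b)|\le F(z).
\]
\item For some approximating sequence, $N^{-2}\log|I_N(z;a,b)|\to F(z)$.
\item If $\mu,\nu$ are regular, then $F(z)$ is finite. If moreover the $a_j$ and $b_j$ are independent with laws $\mu$ and $\nu$, then almost surely
\[
\lim_{N\to\infty}N^{-2}\log|I_N(z;a,b)|=F(z).
\]
\end{enumerate}
\end{thm}

Part (3) includes Hermitian matrices at imaginary coupling. Parts (1) and (2) are extended to all compactly supported measures in Section \ref{sec:Consequences}.

The formula can be read as follows. We have $s^\f_x(\one)+W_\f(y)\ge\Re xy$, so the trial field $s=s^\f$ turns \eqref{eq:Psi} into Kantorovich's dual problem for the transport gain $\Re xy$. That problem measures the largest term in the expansion of $\det(e^{Na_ib_j})$. The amount saved by deforming $s$ inside the disc is exactly the amount of cancellation among the $N!$ terms. Filtrations form the cone over the Tits building of $\mathrm{GL}_q(\C)$, so \eqref{eq:P} is a Dirichlet problem for maps into a building.

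The function $F$ also governs the zeros of the integral.

\begin{cor}\label{cor:Zeros}
Let $\mu,\nu$ be regular, and put $u_N(z)=N^{-2}\log|I_N(z;a,b)|$.
\begin{enumerate}
\item For independent eigenvalues, almost surely $u_N\to F$ in $L^1_{\mathrm{loc}}(\C)$, and the counting measure of the zeros of $I_N(\,\cdot\,;a,b)$, divided by $N^2$, converges vaguely to $\frac1{2\pi}\Delta F$.
\item If $F$ is harmonic on a domain $O\ni0$, then $u_N\to F$ in $L^1_{\mathrm{loc}}(O)$ for every approximating sequence.
\end{enumerate}
\end{cor}

The zeros can fill an open set, and $F$ need not be an analytic continuation of the strong coupling free energy.

\begin{cor}\label{cor:Disc}
If $\mu$ and $\nu$ are uniform on $D_1$, then $F(z)=0$ for $|z|\le1$ and $F(z)=\frac12(|z|-1-\log|z|)$ for $|z|\ge1$. The limiting density of zeros is $1/(4\pi|z|)$ on $|z|>1$.
\end{cor}

\subsection{Results}
The proof has three stages.

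\subsubsection{Exact formulas}
Section \ref{sec:Exact} works at finite $N$. Maximizing over $b$ against the weight $W_\f$ replaces the oscillatory integral by a positive Pick determinant $P_\f(a)$. An inequality for Wronskians then shows that nearby points of $a$ may be merged at small cost.

\subsubsection{Confluent asymptotics}
Section \ref{sec:Confluent} computes $P_\f(a)$ when $a$ takes few distinct values. The determinant is then controlled by a matrix inner function, which leads to a linear differential equation with coefficients of order $N$. The growth rates of its solutions form a field, and two applications of Green's formula identify the limit with \eqref{eq:P}. This is Theorem \ref{thm:Confluent}, the centre of the paper.

\subsubsection{Functional asymptotics}
Section \ref{sec:Functional} removes the confluence, undoes the maximization over $b$, and passes from extremal spectra to random ones.

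\subsection{Context}
For real data, the free energy was predicted by Matytsin \cite{Matytsin} and established in \cite{GZ}. See \cite{BGH} for extensions and \cite{MM} for recent work on computing it. These results rely on a positive integrand. The Taylor coefficients at $z=0$ were studied by Collins \cite{Collins} and by Goulden, Guay-Paquet and Novak \cite{GGN}, and \cite{Novak} addresses the topological expansion on a small complex polydisc. Guionnet and Ma\"ida \cite{GM} treat small complex coupling in rank one. Gross and Matytsin \cite{GrM} proposed reaching imaginary arguments by analytic continuation, and Tate and Zelditch \cite{TZ} gave a counterexample to the resulting conjecture on characters. We know of no earlier formula, proved or conjectured, for general complex spectra at large coupling. Our proof uses neither \cite{GZ} nor \cite{Novak}. It concerns the modulus of $I_N$ at order $N^2$, and says nothing about higher genus terms or the Br\'ezin-Gross-Witten integral.

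Several ideas are borrowed. The use of energy minimization to measure cancellation goes back to Stahl \cite{Stahl} and Gonchar and Rakhmanov \cite{GR}. Harmonic maps to buildings are due to Gromov and Schoen \cite{GS}, and their role in WKB asymptotics was found by Katzarkov, Noll, Pandit and Simpson \cite{KNPS}. This picture motivated Section \ref{sec:Confluent}, although none of that theory is needed there. Lemma \ref{lem:OneVariable} is a standard type of estimate for exponential sums \cite{Tijdeman}, and Section \ref{sec:Lower} adapts the classical extremal property of Fekete points \cite{ST}. The one deep input is a theorem of Karp and Purbhoo \cite{KP}.

\section{Exact Formulas}\label{sec:Exact}

Since $I_N(z;a,b)=I_N(1;za,b)$, we take $z=1$ until Section \ref{sec:Consequences} and write $I_N(a,b)$. Constants $C$ never depend on $N$.

\subsection{Determinants}
Let $V(a)=\prod_{i<j}(a_j-a_i)$. For holomorphic functions $f_1,\dots,f_N$, write
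\[
[f_1,\dots,f_N](a)=\frac{\det(f_j(a_i))}{V(a)}=\det\big(f_j[a_1,\dots,a_i]\big).
\]
The last entries are divided differences, so the $a_i$ may coincide. The formula of Harish-Chandra and Itzykson-Zuber \cite{HC,IZ} is
\begin{equation}\label{eq:HCIZ}
I_N(a,b)=c_N\frac{K(a,b)}{V(b)},\qquad K(a,b)=[e^{Nb_1x},\dots,e^{Nb_Nx}](a),
\end{equation}
where $c_N=N^{-N(N-1)/2}\prod_{k<N}k!$. Note that $N^{-2}\log c_N\to-\frac34$, and that $|I_N|\le e^{r^2N^2}$ when all eigenvalues lie in $\Dbar_r$.

The letters $\xi_j$ denote independent uniform points of $D_1$, and $\mu^\epsilon$ is the convolution of $\mu$ with the law of $\epsilon\xi_1$. For entire $f$,
\begin{equation}\label{eq:Submean}
\log|f(b)|\le\E\log|f(b+\epsilon\xi)|.
\end{equation}
If $\tau$ is a difference of two measures of finite energy, its energy norm is $\|\tau\|=(-\Sigma(\tau))^{1/2}$. We use the standard facts that $\|\mu^\epsilon-\mu\|\to0$ and $\Sigma(\mu^\epsilon)\to\Sigma(\mu)$ as $\epsilon\to0$, and that
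\begin{equation}\label{eq:Dual}
\Big|\int f\,\mathrm d\tau\Big|\le C\|\nabla f\|_{L^2(D_1)}\|\tau\|
\end{equation}
when $f$ is Lipschitz and $\tau$ is supported in $D_1$.

\subsection{Basic bounds}

\begin{lem}\label{lem:OneVariable}
Let $r\ge1$.
\begin{enumerate}
\item If $b\in\Dbar_r^N$ and $\prod_j(\partial_x-Nb_j)\phi=0$, then
\[
|\phi(x)|\le e^{(2r+1)N|x|}\max_{\Dbar_1}|\phi|.
\]
\item Fix all but one of the $2N$ arguments of $I_N$ in $\Dbar_r$, and let $f$ be the resulting function. Unless $f\equiv0$, we have on $\Dbar_r$
\[
\log|f(x)|=\sum_{i=1}^d\log|x-\zeta_i|+h(x),
\]
where $d\le CN$, $|\zeta_i|\le3r$, $|\nabla h|\le CN$, and $C$ depends only on $r$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $M=|\phi(x_0)|$ be the maximum on $\Dbar_1$, and let $\phi_k=\prod_{j\le k}(\partial_x-Nb_j)\phi$. By Newton interpolation, $\phi(x)=\sum_{k<N}\phi_k(0)\psi_k(x)$, where $\psi_k(x)$ is the divided difference of $y\mapsto e^{xy}$ at $Nb_1,\dots,Nb_{k+1}$. We have $|\psi_k(x)|\le e^{Nr|x|}|x|^k/k!$, and Cauchy's estimate gives $|\phi_k(0)|\le((r+1)N)^kM$. This proves (1).

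In (2) we may suppose that the free variable is $a_1$. By \eqref{eq:HCIZ}, part (1) applies to $\phi(x)=f(x)\prod_{j\ge2}(x-a_j)$, so $|\phi|\le e^{CN}M$ on $\Dbar_{8r}$. By Jensen's formula at $x_0$, the function $\phi$ has at most $CN$ zeros in $\Dbar_{3r}$. Divide them out, and let $h$ be the logarithm of the modulus of the quotient. Then $h\le\log M+CN$ by the maximum principle on $\Dbar_{8r}$, while $h(x_0)\ge\log M-CN$. Harnack's inequality on $D_{3r}$ bounds $\nabla h$ on $\Dbar_r$. Finally, delete $a_2,\dots,a_N$ from the list of zeros.
\end{proof}

In particular, for every probability measure $\sigma$ on $\Dbar_r$,
\begin{equation}\label{eq:Move}
\max_{\Dbar_r}\log|f|\le\int\log|f|\,\mathrm d\sigma+CN(1+\kappa(\sigma)),
\end{equation}
where $\kappa(\sigma)=\sup_\zeta\int\log^+(1/|x-\zeta|)\,\mathrm d\sigma(x)$.

\subsection{Pick determinants}
Fix a frame $\f$ and put $E(x)=\operatorname{diag}(e^{N(xy_l-w_l)})$. Let $H^2$ be the Hardy space of column vector functions on $D_R$, with orthonormal basis $(x/R)^je_l$. For $a\in D_R^N$, define a surjection $L_a\colon H^2\to\C^N$ and a positive number $P_\f(a)$ by
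\[
L_ak=\big((\one Ek)[a_1,\dots,a_i]\big)_{i=1}^N,\qquad P_\f(a)=\det(L_aL_a^*)^{1/2}.
\]
By Hadamard's inequality,
\begin{equation}\label{eq:Hadamard}
\big|[\one Ek_1,\dots,\one Ek_N](a)\big|\le P_\f(a)\prod_j\|k_j\|,
\end{equation}
with equality for an orthonormal basis of $(\ker L_a)^\perp$. Cauchy's estimate gives $P_\f\le e^{CN^2}$ on $\Dbar_r^N$ for each $r<R$.

\begin{lem}\label{lem:Compare}
For all $b\in\C^N$ we have $|K(a,b)|\le P_\f(a)\,e^{N\sum_jW_\f(b_j)}$. Conversely, if $W_0(y)\le w_l+\frac R2|y-y_l|$ for all $l$ and $y$, then
\[
P_\f(a)\le(Cq)^{N/2}\sup_{b\in\C^N}|K(a,b)|\,e^{-N\sum_jW_0(b_j)}.
\]
\end{lem}

\begin{proof}
If $l$ attains the minimum defining $W_\f(y)$, then $e^{Nxy-NW_\f(y)}=\one Ek$ with $k=e^{Nx(y-y_l)-NR|y-y_l|}e_l$. Since $\|k\|\le1$, the first claim follows from \eqref{eq:Hadamard}.

For $j\ge1$, Cauchy's formula writes $\one E(x)(x/R)^je_l$ as the average of
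\[
\frac{j!}{(NRu)^j}\,e^{-Nw_l}\,e^{Nx(y_l+u)}
\]
over the circle $|u|=2j/(NR)$. For $j=0$ take $u=0$. On this circle $W_0(y_l+u)\le w_l+j/N$, so the coefficient of $e^{Nx(y_l+u)}$ has modulus at most $e\sqrt{j+1}\,2^{-j}e^{-NW_0(y_l+u)}$. Now expand $\det L_aL_a^*$ by the Cauchy-Binet formula, bound each minor by multilinearity, and use $\sum_j(j+1)4^{-j}<\infty$.
\end{proof}

\subsection{Wronskians}
For a Young diagram $\alpha$, let $\chi^\alpha$ be the corresponding character of the symmetric group and $S_\alpha$ the Schur polynomial.

\begin{thm}[{Karp and Purbhoo \cite[Theorem 1.3(v)]{KP}}]\label{thm:KP}
Let $g_1,\dots,g_n$ be polynomials whose Wronskian is a nonzero multiple of $\prod_{i=1}^d(x+\zeta_i)$. There are a unit vector $v$ in an irreducible unitary representation of $\mathrm S(d)$ and a constant $c_0\neq0$ such that, for every $\alpha$ with at most $n$ rows,
\[
\sum_{\substack{J\subseteq\{1,\dots,d\}\\|J|=|\alpha|}}\Big(\prod_{i\notin J}\zeta_i\Big)\sum_{\pi\in\mathrm S(J)}\chi^\alpha(\pi)\,\pi v=c_0\det\big(g_j^{(\alpha_i+n-i)}(0)\big)\,v.
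\]
\end{thm}

\begin{lem}\label{lem:Wronskian}
Let $G=[g_1,\dots,g_n]$ for polynomials $g_j$, and suppose $G(x,\dots,x)=c\prod_{i=1}^d(x+\zeta_i)$ with $c\ne0$. Then $|G(u)|\le|c|\prod_i(|\zeta_i|+\delta)$ for all $u\in\Dbar_\delta^n$.
\end{lem}

\begin{proof}
The polynomial $G(x,\dots,x)$ is proportional to the Wronskian. The Cauchy-Binet formula and the dimension formulas give
\begin{gather*}
G(u)=\pm\sum_\alpha\frac{\det\big(g_j^{(\alpha_i+n-i)}(0)\big)}{\prod_i(\alpha_i+n-i)!}\,S_\alpha(u),\\
\frac{S_\alpha(1^n)}{\prod_i(\alpha_i+n-i)!}=\frac{\chi^\alpha(1)}{|\alpha|!\prod_{i<n}i!}.
\end{gather*}
For fixed $J$, the operators $\Pi_J^\alpha=\frac{\chi^\alpha(1)}{|\alpha|!}\sum_{\pi\in\mathrm S(J)}\chi^\alpha(\pi)\pi$ are mutually orthogonal projections. By Theorem \ref{thm:KP},
\[
G(u)=c'\sum_J\Big(\prod_{i\notin J}\zeta_i\Big)\sum_{|\alpha|=|J|}\langle\Pi_J^\alpha v,v\rangle\frac{S_\alpha(u)}{S_\alpha(1^n)}
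\]
for some constant $c'$. When $|J|=d$, irreducibility forces $\sum_\alpha\langle\Pi_J^\alpha v,v\rangle\in\{0,1\}$. Comparing coefficients of $x^d$ on the diagonal therefore gives $c'=c$. Since $S_\alpha$ has nonnegative coefficients, the inner sum has modulus at most $\delta^{|J|}$.
\end{proof}

\begin{prop}\label{prop:Merge}
Fix $\f$ and $r<R$. Divide the entries of $a\in\Dbar_r^N$ into groups of sizes $m_1,\dots,m_p$, the $k$th lying within $\delta_k$ of a point $o_k$ with $|o_k|+\epsilon\le r$. Form $a'$ by replacing every entry of the $k$th group with $o_k+\epsilon\xi_k$. For large $N$,
\[
\log P_\f(a)\le\E\log P_\f(a')+CN\sum_km_k\log(1+2\delta_k/\epsilon)+C,
\]
where $C$ depends only on $\f$ and $r$.
\end{prop}

\begin{proof}
Rescale so that $R=1$. Let $k_1,\dots,k_N$ be an orthonormal basis of $(\ker L_a)^\perp$. The kernel contains all multiples of $\prod_i(x-a_i)$, so each entry of $k_j$ is a polynomial of degree less than $N$ divided by $\prod_i(1-\bar a_ix)$. Hence $|\one Ek_j|\le C^N$ on a fixed disc of radius between $1$ and $1/r$. Let $f_j$ be the Taylor polynomial of $\one Ek_j$ of degree $MN$. If the integer $M=M(\f,r)$ is large, then by altering the first entry of $k_j$ we can write $f_j=\one E\tilde k_j$ with $\|\tilde k_j-k_j\|\le e^{-N}$. Put $G=[f_1,\dots,f_N]$. For large $N$,
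\[
|G(a)|=P_\f(a)\,|\det\langle\tilde k_j,k_i\rangle|\ge\tfrac12P_\f(a),\qquad|G(a')|\le2P_\f(a').
\]

Merge one group at a time. Let $n=m_k$, and fix the variables outside the $k$th group. After a unimodular change of the $f_j$, we may suppose that $n$ of them are divisible by the monic polynomial whose roots are the fixed variables. As a function of the group, $G$ is then a constant times $[g_1,\dots,g_n]$, where the $g_j$ are the quotients. Its restriction to the diagonal has degree at most $nMN$. Apply Lemma \ref{lem:Wronskian} with origin $o_k$, together with the inequality
\[
\E\log|\epsilon\xi_k+\zeta|\ge\log\max(|\zeta|,\epsilon/2)\ge\log(|\zeta|+\delta_k)-\log(1+2\delta_k/\epsilon).
\]
Merging the group thus lowers $\E\log|G|$ by at most $nMN\log(1+2\delta_k/\epsilon)$.
\end{proof}

\section{Confluent Asymptotics}\label{sec:Confluent}

\subsection{Confluent spectra}
Let $X_p=\{x_1,\dots,x_p\}$ be a sequence of uniformly bounded sets, where $p\to\infty$, possibly along a subsequence. Write $\mu_p$ for the uniform probability measure on $X_p$, and $\mu_{p,\rho}$ for the uniform probability measure on the circles $|x-x_k|=\rho$. The sequence is \emph{well spread} for $\mu$ if distinct points of $X_p$ are at least $cp^{-3}$ apart, with $c>0$ fixed, and $\|\mu_{p,\rho}-\mu\|\to0$ for $\rho=p^{-4}$. When the discs are disjoint,
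\[
\|\mu_{p,\rho}-\mu_{p,\rho'}\|^2=p^{-1}|\log(\rho/\rho')|.
\]
So the convergence is uniform for $p^{-6}\le\rho\le p^{-4}$, and the notion is invariant under dilation.

\begin{lem}\label{lem:Spread}
Let $o_1,\dots,o_p$ be bounded points, depending on $p$, whose empirical measures converge to $\sigma$. Along a subsequence, the sets $\{o_k+\epsilon\xi_k\}$ are almost surely well spread for $\sigma^\epsilon$. Every measure of finite energy supported in $D_r$ has a well spread sequence in $D_r$.
\end{lem}

\begin{proof}
Two given points are within $p^{-3}$ of each other with probability at most $p^{-6}\epsilon^{-2}$. For $\rho=p^{-4}$, independence gives $\E\|\mu_{p,\rho}-\E\mu_{p,\rho}\|^2=O(p^{-1}\log p)$. The measures $\E\mu_{p,\rho}$ have uniformly bounded densities and converge weakly to $\sigma^\epsilon$, hence also in norm. The Borel-Cantelli lemma gives the first claim. The second follows by letting $\epsilon\to0$ diagonally.
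\end{proof}

\begin{thm}\label{thm:Confluent}
Fix a frame $\f$ and $r<R$. Let $X_p\subset\Dbar_r$ be well spread for $\mu$, and let $a\in\C^N$ list each point of $X_p$ either $\lfloor N/p\rfloor$ or $\lceil N/p\rceil$ times. Then
\[
\lim_{p\to\infty}\limsup_{N\to\infty}\Big|N^{-2}\log P_\f(a)-\mathcal P_\f(\mu)+\tfrac12\Sigma(\mu)\Big|=0.
\]
\end{thm}

The proof fills this section. The statement is invariant under $x\mapsto x/R$, $y_l\mapsto Ry_l$, so we take $R=1$. We assume $p$ is large. Constants $C$ are independent of $N$, $p$ and the parameter $t$ below. The symbol $\oint$ means integration over the unit circle against arc length, and $\partial_n$ is the outward normal derivative. Filtrations are evaluated on row vectors.

\subsection{Gaps}
For a filtration $s$ and a subspace $0\ne Z\ne\C^q$, define the \emph{gap}
\[
g_Z(s)=\Big(\min_{v\notin Z}s(v)-\max_{v\in Z}s(v)\Big)_+.
\]
It is positive exactly when $Z$ is a sublevel set of $s$, and it then equals $\lambda_{j+1}-\lambda_j$ with $j=\dim Z$. The subspaces with positive gap form a chain, and
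\begin{equation}\label{eq:Gaps}
s(v)=\lambda_q-\sum_{Z\ni v}g_Z(s)=\lambda_1+\sum_{Z\not\ni v}g_Z(s).
\end{equation}
Conversely, a number $\lambda_q$ and nonnegative gaps supported on a chain define a filtration by \eqref{eq:Gaps}.

The gaps and jumps of a field are Lipschitz. The open sets $\{g_Z>0\}$ with $\dim Z$ fixed are disjoint, so only countably many subspaces occur. We shall often use the fact that two Lipschitz functions have equal gradients almost everywhere on the set where they agree. For example, $|\nabla s(\one)|\le|\nabla\lambda|$ almost everywhere.

For $0\le t\le1$, put
\[
\mathcal E(t)=\inf\Big\{\Dir(s)+\int s(\one)\,\mathrm d\mu\ :\ s=ts^\f\text{ on }\partial D_1\Big\}.
\]
This is finite by the gradient bound just noted, since $\mu$ has finite energy. We have $\mathcal P_\f(\mu)=\mathcal E(1)-\Dir(s^\f)$, and
\begin{equation}\label{eq:E0}
\mathcal E(0)=\frac12\iint\log\Big|\frac{x-x'}{1-x\overline{x'}}\Big|\,\mathrm d\mu\,\mathrm d\mu.
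\end{equation}
Indeed, the right side is the minimum of $\frac1{4\pi}\int|\nabla f|^2+\int f\,\mathrm d\mu$ over scalar $f$ vanishing on the circle, which gives one inequality. For the other, use the field equal to the nonpositive Green potential of $\mu^\epsilon$ on the line $\C\one$, and to $0$ off that line.

\subsection{Inner functions}
Let $P_t$, $L$ and $E$ be the objects attached to $a$ and to the frame with data $(ty_l,tw_l)$. Put
\[
\Bl=\prod_{i=1}^N\frac{x-a_i}{1-\bar a_ix},\qquad\Bl_p=\prod_{k=1}^p\frac{x-x_k}{1-\bar x_kx}.
\]
The space $\ker L$ is invariant under multiplication by $x$ and has codimension $N$. By the Beurling-Lax theorem \cite{Peller}, it equals $\Theta H^2$ for a rational $q\times q$ matrix $\Theta$ which is contractive in the disc and unitary on the circle, and whose determinant is a Blaschke product of degree $N$. Define
\[
Y=E\Theta,\qquad\Gamma=N^{-1}Y^{-1}Y'.
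\]
The row $\one Y$ is divisible by $\Bl$, so $|\det\Theta|=|\Bl|$. For a subspace $Z$ with orthonormal basis $v_1,\dots,v_j$, let
\[
u_Z^N=N^{-1}\log|v_1Y\wedge\dots\wedge v_jY|.
\]
This function is subharmonic, and
\begin{equation}\label{eq:Mass}
\Delta u^N_{\C^q}=2\pi\mu_a,\qquad\Delta u_Z^N\ge2\pi\mu_a\quad\text{if }\one\in Z.
\end{equation}
Write $u_J^N$ when $Z$ is the coordinate subspace indexed by $J$. Define the \emph{flux}
\[
\Xi_N(t)=\frac1{2\pi}\oint\sum_lh_l\varphi_l,\qquad\varphi_l=\partial_nu^N_{\{l\}}.
\]

\begin{lem}\label{lem:Inner}
We have $\|\Gamma\|\le C/|\Bl_p|$ on $\Dbar_1$. On the circle, $|\varphi_l|\le C$ and $\partial_nu_J^N=\sum_{l\in J}\varphi_l$. Finally,
\begin{equation}\label{eq:Derivative}
\frac{\mathrm d}{\mathrm dt}N^{-2}\log P_t=\Xi_N(t)-2t\,\Dir(s^\f).
\end{equation}
\end{lem}

\begin{proof}
On the circle, $Q=N^{-1}x\Theta'\Theta^*=(2N)^{-1}\partial_n(\Theta\Theta^*)$ is positive semidefinite, with trace $|\Bl'|/N\le(1+r)/(1-r)$. Hence
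\[
\Gamma=t\,\Theta^{-1}\operatorname{diag}(y_l)\,\Theta+N^{-1}\Theta^{-1}\Theta'
\]
is bounded there by $C$. In the disc, $Y=Y_0\operatorname{diag}(\Bl,1,\dots,1)Y_1$, with $Y_0$ constant, $Y_1$ holomorphic, and both invertible. So $\Gamma$ has only simple poles, located in $X_p$, and the maximum principle for $\Bl_p\Gamma$ proves the first claim.

Differentiating the principal minors of $\Theta\Theta^*$ gives
\[
\partial_nu_J^N=\sum_{l\in J}(t\,\partial_nh_l+Q_{ll}),
\]
which is the second claim.

Let $\beta$ be multiplication by $\operatorname{diag}(xy_l-w_l)$, and let $\Pi$ be the projection onto $(\Theta H^2)^\perp$. Since $\partial_tL=NL\beta$, we have $\partial_t\log P_t=N\Re\Tr\beta\Pi$. The kernel of $\Pi$ on the diagonal is $(1-\Theta\Theta^*)/(1-|x|^2)$, which tends to $NQ$ at the circle. Thus
\[
\partial_t\log P_t=\frac{N^2}{2\pi}\oint\sum_lh_lQ_{ll}.
\]
Since $\frac1{2\pi}\oint\sum_lh_l\partial_nh_l=2\Dir(s^\f)$, this is \eqref{eq:Derivative}.
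\end{proof}

\subsection{The limiting field}
Fix $p$, $t$ and a free ultrafilter on the positive integers. Until Section \ref{sec:Integration}, limits in $N$ are taken along this ultrafilter, and $o(1)$ refers to $p\to\infty$, uniformly in the ultrafilter. Let $\Omega_\rho$ be the set of points of $\Dbar_1$ at distance at least $\rho$ from $X_p$.

Using the Hilbert-Schmidt norm, define the subharmonic functions
\[
T_j^N=\frac1N\log\|{\wedge^jY}\|=\frac1{2N}\log\sum_{|J|=j}e^{2Nu_J^N}.
\]
The singular values of $\wedge^j\Theta$ lie between $|\Bl|$ and $1$. Together with Lemma \ref{lem:Inner}, this shows that each $u^N$ among the $u^N_Z$ and $T_j^N$ satisfies
\begin{equation}\label{eq:Bounds}
N^{-1}\log|\Bl|-C\le u^N\le C,\qquad|\nabla u^N|\le C/|\Bl_p|,\qquad\int_{D_1}\Delta u^N\le C.
\end{equation}
The limits $u_Z$ and $T_j$ therefore exist, uniformly on each $\Omega_\rho$ and in $L^1(D_1)$, and are subharmonic in $D_1$. Integration by parts against a cutoff, with the last bound in \eqref{eq:Bounds}, shows that the gradients converge in $L^2_{\mathrm{loc}}(D_1\setminus X_p)$. They also converge in $L^1(D_1)$, because $1/|\Bl_p|$ is integrable.

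For $x\notin X_p$ and $v\neq0$, define
\[
s_x(v)=\inf\Big\{\lim_NN^{-1}\log|v_NY(x)|\ :\ v_N\to v\Big\}.
\]

\begin{lem}\label{lem:Field}
Each $s_x$ is a filtration. The family $s$ is Lipschitz on each $\Omega_\rho$ with $\rho\le p^{-4}$, and equals $ts^\f$ on the circle. Its jumps satisfy $T_j=\lambda_{q-j+1}+\dots+\lambda_q$. Moreover:
\begin{enumerate}
\item If $g_Z(s_x)>0$ and $Z'$ is a complement of $Z$, then $u_{Z'}(x)=T_{\dim Z'}(x)$.
\item For every complete flag $Z_1\subset\dots\subset Z_q$, with $u_{Z_0}=0$,
\[
\sum_j|\nabla(u_{Z_j}-u_{Z_{j-1}})|^2=|\nabla\lambda|^2\quad\text{almost everywhere}.
\]
\item For $p^{-6}\le\rho\le p^{-4}$, we have $\int_{\Omega_\rho}|\nabla\lambda|^2\le C$ and $\int_{D_1\setminus\Omega_\rho}|\nabla\lambda|=o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $x$. Choose orthonormal rows $f_j^N$ such that the rows $f_j^NY(x)$ are orthogonal, with nondecreasing norms. Put $f_j=\lim f_j^N$ and $\lambda_j=\lim N^{-1}\log|f_j^NY(x)|$. Let $v=\sum_{j\le k}c_jf_j$ with $c_k\neq0$. Every sequence $v_N\to v$ has growth rate at least $\lambda_k$, and $v_N=\sum_{j\le k}c_jf_j^N$ attains it. So $s_x$ is a filtration with jumps $\lambda_j$, and the formula for $T_j$ follows. The Lipschitz property comes from the bound on $\Gamma$. The boundary values come from the unitarity of $\Theta$.

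(1) Let $Z'$ be any complement of $\operatorname{span}(f_1,\dots,f_{q-j})$. Its Pl\"ucker coordinate along $f^N_{q-j+1}\wedge\dots\wedge f_q^N$ has a nonzero limit, so $u_{Z'}(x)=T_j(x)$. Every $Z$ with positive gap is such a span.

(2) Take a basis $v_j$ adapted to the flag, and orthonormalize the rows $v_jY$. Let $\tilde\Gamma$ be the matrix of $\Gamma$ in the resulting basis. For a holomorphic vector $\omega$,
\[
\partial\log|\omega|^2=\frac{\langle\omega',\omega\rangle}{|\omega|^2},\qquad\Delta\log|\omega|=2\,\frac{|\omega'|^2|\omega|^2-|\langle\omega',\omega\rangle|^2}{|\omega|^4}.
\]
With $\omega=v_1Y\wedge\dots\wedge v_jY$ and $Y'=NY\Gamma$, this gives, away from $X_p$,
\[
2\partial u^N_{Z_j}=\sum_{i\le j}\tilde\Gamma_{ii},\qquad\Delta u^N_{Z_j}=2N\sum_{i\le j<k}|\tilde\Gamma_{ik}|^2.
\]
By \eqref{eq:Bounds}, the strictly upper triangular part of $\tilde\Gamma$ tends to zero in $L^2$. As $\Gamma$ is locally bounded, $\sum_i|\tilde\Gamma_{ii}|^2$ converges in $L^1_{\mathrm{loc}}(D_1\setminus X_p)$ to the sum of the squared moduli of the eigenvalues of $\lim_N\Gamma$. The left side of (2) is therefore independent of the flag.

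At each point $x$, Gaussian elimination gives a coordinate flag with every $Z_j$ complementary to $\operatorname{span}(f_1,\dots,f_{q-j})$. For this flag $u_{Z_j}(x)=T_j(x)$ for all $j$. There are finitely many coordinate flags, so (2) follows.

(3) Let $U_\rho$ be the nonpositive Green potential of $\mu_{p,\rho}$. Put
\[
v=U_\rho+\max_{|J|=j}\sum_{l\in J}th_l,\qquad u=\max(T_j,v).
\]
On $\Omega_\rho$ we have $U_\rho=\lim N^{-1}\log|\Bl|$, so the bound on the singular values of $\wedge^j\Theta$ gives $u=T_j$ there. The functions $u\ge v$ are bounded, subharmonic, Lipschitz near the circle, and equal on it. Hence $\int\nabla(u-v)\cdot\nabla(u+v)\le0$. It follows that
\[
\int_{\Omega_\rho}|\nabla T_j|^2\le\int_{D_1}|\nabla v|^2\le C,
\]
where the last step uses $\|\mu_{p,\rho}-\mu\|\to0$.

Finally, $T_j$ is a bounded harmonic function plus a Green potential of mass at most $C$. So $\int_S|\nabla T_j|\le C\operatorname{area}(S)^{1/2}$ for measurable $S$ in a fixed compact subset of $D_1$. This gives the second estimate.
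\end{proof}

Next we remove the singularities of $s$.

\begin{lem}\label{lem:Fill}
There are $\rho\in[p^{-5},p^{-4}]$ and a field $\hat s$, with jumps $\hat\lambda_j$, such that $\hat s=s$ on $\Omega_\rho$ and
\[
\int_{D_1\setminus\Omega_\rho}|\nabla\hat\lambda|^2=o(1).
\]
The field $\hat s$ is constant on each disc $|x-x_k|\le\rho/2$, and each of its gaps attains its minimum over $|x-x_k|\le\rho$ at $x_k$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:Field}(3), integration against $\mathrm d\rho/\rho$ gives a radius in the stated range such that
\[
\sum_k\rho\int_{|x-x_k|=\rho}|\partial_{\mathrm{tan}}\lambda|^2\le\frac C{\log p}.
\]
Let $s^k$ be the filtration whose top jump and gaps are the minima of those of $s$ over the $k$th circle. For $\tau\le\rho$, put
\[
\hat s_{x_k+\tau e^{i\theta}}=s^k+(2\tau/\rho-1)_+\big(s_{x_k+\rho e^{i\theta}}-s^k\big).
\]
The chain of $s^k$ is contained in the chain of $s$ at every point of the circle. By \eqref{eq:Gaps}, $\hat s$ is therefore a field, whose gaps and jumps are interpolated by the same formula.

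If $\lambda_{j+1}-\lambda_j$ is positive on the whole circle, then by connectedness it is the gap of a single subspace. In all cases, then, the difference of consecutive jumps of $s^k$ is the minimum of $\lambda_{j+1}-\lambda_j$ over the circle. So the jumps of $s^k$ differ from those of $s$ on the circle by at most $C$ times the oscillation of $\lambda$ there. The energy of $\hat s$ in the $k$th disc is thus at most $C\rho\int_{|x-x_k|=\rho}|\partial_{\mathrm{tan}}\lambda|^2$.
\end{proof}

\subsection{Flux inequalities}
Keep this $\rho$, and write
\[
\Xi=\lim_N\Xi_N(t),\qquad\Dir_0=\frac1{4\pi}\int_{\Omega_\rho}|\nabla\lambda|^2.
\]
Both lemmas below use Green's formula
\[
\oint f\,\partial_nu^N=\int\nabla f\cdot\nabla u^N+\int f\,\Delta u^N
\]
for Lipschitz $f$. It applies because $u^N$ is smooth on $\Dbar_1$ apart from logarithmic poles.

\begin{lem}\label{lem:FluxUpper}
If $s'$ is a fixed field equal to $t's^\f$ on the circle, where $0\le t'\le1$, then
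\[
t'\,\Xi\le\Dir_0+\Dir(s')+\int s'(\one)\,\mathrm d\mu+o(1).
\]
\end{lem}

\begin{proof}
Let $\lambda'_j$ and $g'_Z$ be the jumps and gaps of $s'$. On the circle only coordinate subspaces have positive gap. By Lemma \ref{lem:Inner} and \eqref{eq:Gaps},
\[
\lambda_q'\,\partial_nu^N_{\C^q}-\sum_Zg_Z'\,\partial_nu_Z^N=\sum_ls'(e_l)\varphi_l=t'\sum_lh_l\varphi_l.
\]
Apply Green's formula to each term, and use \eqref{eq:Mass} and \eqref{eq:Gaps}:
\[
t'\,\Xi_N(t)\le\frac1{2\pi}\int\Big(\nabla\lambda_q'\cdot\nabla u^N_{\C^q}-\sum_Z\nabla g_Z'\cdot\nabla u_Z^N\Big)+\int s'(\one)\,\mathrm d\mu_a.
\]
We may pass to the limit in $N$. Indeed $\sum_Z|\nabla g'_Z|$ is bounded, so \eqref{eq:Bounds} controls the tails of the sum uniformly in $N$.

Partition the disc into countably many sets according to the chain of $s'_x$, and complete each chain to a flag $(Z_j)$. On the corresponding set, summation by parts shows that the limiting integrand equals
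\[
\sum_j\nabla\lambda_j'\cdot\nabla(u_{Z_j}-u_{Z_{j-1}})
\]
almost everywhere. By Lemma \ref{lem:Field}(2), this is at most $|\nabla\lambda'||\nabla\lambda|$. The contribution of $\Omega_\rho$ is thus at most $\Dir(s')+\Dir_0$. The rest is $o(1)$ by Lemma \ref{lem:Field}(3). Finally, $\mu_p\to\mu$ weakly.
\end{proof}

\begin{lem}\label{lem:FluxLower}
We have $t\,\Xi\ge\Dir_0+\mathcal E(t)-o(1)$.
\end{lem}

\begin{proof}
For $1\le j<q$, put $\gamma_j=\hat\lambda_{q-j+1}-\hat\lambda_{q-j}\ge0$. On the circle, $\partial_nT_j^N$ is the average of the sums $\sum_{l\in J}\varphi_l$ with weights proportional to $\exp(2Nt\sum_{l\in J}h_l)$. Apart from one maximizing $J$, each weight is at most $e^{-2N\gamma_j}$. Since $\gamma_je^{-2N\gamma_j}=O(1/N)$,
\[
\hat\lambda_1\partial_nT_q^N+\sum_{j<q}\gamma_j\,\partial_nT_j^N=t\sum_lh_l\varphi_l+O(1/N).
\]
Let $O_k$ be the open disc $|x-x_k|<\rho$, on which $\gamma_j\ge\gamma_j(x_k)$. Apply Green's formula and let $N\to\infty$. The mass of an open set is lower semicontinuous under weak convergence, so
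\begin{equation}\label{eq:Lower}
t\,\Xi\ge\frac1{2\pi}\int\nabla\hat\lambda\cdot\nabla\lambda+\int\hat\lambda_1\,\mathrm d\mu_p+\frac1{2\pi}\sum_{k}\sum_{j<q}\gamma_j(x_k)\int_{O_k}\Delta T_j.
\end{equation}

Suppose that $\gamma_j(x_k)>0$ is the gap of a subspace $Z$ with $\one\notin Z$. Choose a complement $Z'\ni\one$. Then $g_Z(s)>0$ near $\partial O_k$, so $T_j=u_{Z'}$ near $\partial O_k$ by Lemma \ref{lem:Field}(1). These two subharmonic functions therefore have the same Riesz mass in $O_k$, and by \eqref{eq:Mass} this mass is at least $2\pi/p$. By \eqref{eq:Gaps}, the last two terms of \eqref{eq:Lower} add up to at least
\[
\int\hat s(\one)\,\mathrm d\mu_p=\int\hat s(\one)\,\mathrm d\mu_{p,\rho/2}=\int\hat s(\one)\,\mathrm d\mu+o(1).
\]
The last step uses \eqref{eq:Dual} and $\Dir(\hat s)\le C$.

The first term of \eqref{eq:Lower} is $2\Dir_0+o(1)$. Indeed $\nabla\hat\lambda$ vanishes outside $\Omega_{\rho/2}$, and the integral over $\Omega_{\rho/2}\setminus\Omega_\rho$ is $o(1)$ by the Cauchy-Schwarz inequality and Lemmas \ref{lem:Field}(3) and \ref{lem:Fill}. Since $\Dir(\hat s)=\Dir_0+o(1)$ and $\hat s$ competes in the definition of $\mathcal E(t)$, the lemma follows.
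\end{proof}

\subsection{Integration of the flux}\label{sec:Integration}
We now prove Theorem \ref{thm:Confluent}. Subtract Lemma \ref{lem:FluxLower} from Lemma \ref{lem:FluxUpper}. The ultrafilter and the field $s'$ were arbitrary, so for all $t,t'\in[0,1]$,
\[
\limsup_{p\to\infty}\limsup_{N\to\infty}\,(t'-t)\,\Xi_N(t)\le\mathcal E(t')-\mathcal E(t).
\]
Since $|\Xi_N|\le C$, the function $\mathcal E$ is Lipschitz. At an interior point of differentiability, letting $t'\to t$ from each side gives
\[
\lim_{p\to\infty}\limsup_{N\to\infty}|\Xi_N(t)-\mathcal E'(t)|=0.
\]
Integrate \eqref{eq:Derivative} and apply Fatou's lemma. In the same iterated sense,
\[
N^{-2}\log P_1-N^{-2}\log P_0\longrightarrow\mathcal E(1)-\mathcal E(0)-\Dir(s^\f)=\mathcal P_\f(\mu)-\mathcal E(0).
\]
Cauchy's determinant gives $P_0^2=q^N\prod_{i,j}(1-a_i\bar a_j)^{-1}$. By \eqref{eq:E0}, $N^{-2}\log P_0$ tends to $\mathcal E(0)-\frac12\Sigma(\mu)$. This completes the proof. \qed

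\section{Functional Asymptotics}\label{sec:Functional}

\subsection{Upper bound}
We prove Theorem \ref{thm:Main}(1). Fix a frame $\f$ with $\operatorname{supp}\mu\subset D_R$, and a field $s$ with the boundary values of $s^\f$. Choose $r_0<r<R$ with $\operatorname{supp}\mu\subset D_{r_0}$. Only $o(N)$ of the $a_j$ lie outside $D_{r_0}$. By \eqref{eq:Move}, they can be moved inside while lowering $\log|I_N|$ by at most $o(N^2)$. So assume $a\in D_{r_0}^N$.

Let $\epsilon<r-r_0$. Partition $D_{r_0}$ into sets $S_1,\dots,S_n$ with diameter at most $\delta$ and $\mu$-null boundary. Mark a point of each, and let $\sigma$ give mass $\mu(S_i)$ to the $i$th marked point. Put $p_i=(\lceil p\mu(S_i)\rceil-1)_+$. For large $N$ we can divide $a$ into $p$ groups of size $\lfloor N/p\rfloor$ or $\lceil N/p\rceil$, of which $p_i$ lie in $S_i$. Centre these groups at the marked points, and centre the remaining groups, at most $n$ in number, at $0$.

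Apply Proposition \ref{prop:Merge}. The merged points do not depend on $N$, and by Lemma \ref{lem:Spread} they are almost surely well spread for $\sigma^\epsilon$ along a subsequence of $p$. Since $P_\f\le e^{CN^2}$, Theorem \ref{thm:Confluent} and Fatou's lemma give
\[
\limsup_{N\to\infty}N^{-2}\log P_\f(a)\le\mathcal P_\f(\sigma^\epsilon)-\tfrac12\Sigma(\sigma^\epsilon)+C\delta/\epsilon.
\]
Bound $\mathcal P_\f(\sigma^\epsilon)$ using $s$. Letting $\delta\to0$ and then $\epsilon\to0$ yields
\[
\limsup_{N\to\infty}N^{-2}\log P_\f(a)\le\Dir(s)-\Dir(s^\f)+\int s(\one)\,\mathrm d\mu-\tfrac12\Sigma(\mu).
\]
On the other hand, \eqref{eq:HCIZ}, \eqref{eq:Submean} and Lemma \ref{lem:Compare} give
\[
\log|I_N(a,b)|\le\log c_N+\log P_\f(a)+\E\Big[N\sum_jW_\f(b_j+\epsilon\xi_j)-\log|V(b+\epsilon\xi)|\Big].
\]
After division by $N^2$, the expectation tends to $\int W_\f\,\mathrm d\nu^\epsilon-\frac12\Sigma(\nu^\epsilon)$. Let $\epsilon\to0$, and take the infimum over $s$ and $\f$. \qed

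\subsection{Lower bound}\label{sec:Lower}
We prove Theorem \ref{thm:Main}(2). By part (1) we may assume $\Psi(\mu,\nu)>-\infty$. Choose $r\ge1$ with both supports in $D_r$. Let $a$ be as in Theorem \ref{thm:Confluent}, built from sets $X_p\subset D_r$ that are well spread for $\mu$.

For a signed measure $\tau$, put $\|\tau\|_*^2=\iint e^{-|y-y'|^2}\mathrm d\tau\,\mathrm d\tau$. This norm metrizes weak convergence of probability measures on a compact set. Fix a large $M$, let $M'=(2r+1)(r+1)+7M$, and define
\begin{align*}
\mathcal Q(b)&=M\|\mu_b-\nu\|_*^2+M'\int(|y|-r)_+\,\mathrm d\mu_b,\\
W_b(y)&=2M\int e^{-|y-y'|^2}\,\mathrm d(\mu_b-\nu)(y')+M'(|y|-r)_+.
\end{align*}
Moving $b_j$ to $y$ changes $\mathcal Q$ by $(W_b(y)-W_b(b_j))/N$, plus a term between $0$ and $2M/N^2$.

We maximize $N^{-2}\log|K(a,b)|-\mathcal Q(b)$ over $b\in\C^N$. As a function of $b_j$, the determinant $K$ is annihilated by $\prod_i(\partial-Na_i)$. By Lemma \ref{lem:OneVariable}(1) and the choice of $M'$, a coordinate with $|b_j|>r+1$ can be moved into $\Dbar_1$ with a gain. So there is a maximizer $b^*\in\Dbar_{r+1}^N$. Put $W_0=W_{b^*}$.

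Let $\ell_j(y)$ be the factor by which $K(a,b^*)$ changes when $b_j^*$ is moved to $y$. Maximality and Cramer's rule give
\[
|\ell_j(y)|\le e^{N(W_0(y)-W_0(b_j^*))+2M},\qquad K(a,b)=K(a,b^*)\det(\ell_j(b_i)).
\]
Consequently
\begin{equation}\label{eq:Fekete}
\sup_b|K(a,b)|e^{-N\sum W_0(b_j)}\le N!\,e^{2MN}\,|K(a,b^*)|\,e^{-N\sum W_0(b_j^*)}.
\end{equation}

Let $R=2(M'+4M)$ and $\epsilon=1/M$. The function $W_0$ is $R/2$-Lipschitz, and $|W_0|\le2M$ on $\Dbar_r$. Fix an $\epsilon/R$-net $y_1,\dots,y_q$ in $\Dbar_r$, and round $W_0(y_l)$ up to a multiple $w_l$ of $\epsilon$. The resulting frame $\f$ satisfies the hypothesis of Lemma \ref{lem:Compare}, and $W_\f\le W_0+3\epsilon$ on $\Dbar_r$. Hence
\[
\int W_0\,\mathrm d\mu_{b^*}\ge\int W_0\,\mathrm d\nu+2M\|\mu_{b^*}-\nu\|_*^2\ge\int W_\f\,\mathrm d\nu-3\epsilon+2M\|\mu_{b^*}-\nu\|_*^2.
\]
The frame depends on $N$ and $p$, but it belongs to a finite list depending only on $M$. We may therefore combine \eqref{eq:Fekete}, Lemma \ref{lem:Compare} and Theorem \ref{thm:Confluent}. For large $p$, and then all large $N$,
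\[
N^{-2}\log|K(a,b^*)|\ge\Psi(\mu,\nu)-\tfrac12\Sigma(\mu)-5\epsilon+2M\|\mu_{b^*}-\nu\|_*^2.
\]
The left side is bounded above in terms of $r$ alone, so $\|\mu_{b^*}-\nu\|_*^2=O(1/M)$.

Now let $M$ and $p$ tend to infinity sufficiently slowly with $N$. Then $(a,b^*)$ approximates $(\mu,\nu)$. Upper semicontinuity of the logarithmic kernel gives $\limsup N^{-2}\log|V(b^*)|\le\frac12\Sigma(\nu)$. By \eqref{eq:HCIZ},
\[
\liminf_{N\to\infty}N^{-2}\log|I_N(a,b^*)|\ge\Phi(\mu,\nu).
\]
Together with part (1), this proves part (2). \qed

\subsection{Random spectra}
We prove Theorem \ref{thm:Main}(3). Let $\mathcal L_N=\log|I_N(a,b)|$ for independent samples. By H\"older's inequality, a regular measure gives a disc of radius $\tau$ mass at most $C\tau^c$, with $c>0$. So $\kappa(\mu)$ and $\kappa(\nu)$ are finite. Starting from $I_N(0,b)=1$ and applying \eqref{eq:Move} to each $a_j$, we get $\E\mathcal L_N\ge-CN^2$. Part (1) and Fatou's lemma give
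\[
-C\le\limsup_{N\to\infty}N^{-2}\,\E\mathcal L_N\le\Phi(\mu,\nu).
\]
In particular $\Phi(\mu,\nu)$ is finite.

By Lemma \ref{lem:OneVariable}(2), resampling one eigenvalue changes $\mathcal L_N$ by $O(N)$ in $L^4$. Burkholder's inequality for the $2N$ martingale differences gives $\E|\mathcal L_N-\E\mathcal L_N|^4\le CN^6$. Thus $N^{-2}(\mathcal L_N-\E\mathcal L_N)\to0$ almost surely. It remains to prove that
\begin{equation}\label{eq:Goal}
\E\mathcal L_N\ge\log|I_N(a^*,b^*)|-o(N^2),
\end{equation}
where $(a^*,b^*)$ is the sequence from part (2). Let $\Dbar_r$ contain this sequence and both supports. We describe a construction for $\mu$, and treat $\nu$ in the same way.

Fix a small $\eta>0$. Let $n=1$ if $\mu$ lives on a line, and $n=2$ otherwise. Take a square grid of mesh $\delta$ whose lines are $\mu$-null. Intersect each square with the set where the density is at most $M$, and call the intersection a \emph{cell} if its mass is at least $\delta^n/M$. Number the cells $S_1,S_2,\dots$, and let $S_0$ be the remainder. For a suitable $M=M(\eta)$ we have $\mu(S_0)\le\eta$, uniformly in small $\delta$. Let $\mu^{(i)}$ be $\mu$ conditioned on $S_i$, with $\mu^{(0)}=\mu$ if $S_0$ is null, and put
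\[
\sigma_i=(1-\eta)\mu^{(i)}+\eta\mu.
\]

Let $i\ge1$, let $x^*$ lie in the square of $S_i$, and let $|\zeta|\le3r$. Then
\[
\int\log\frac{|x-\zeta|}{|x^*-\zeta|}\,\mathrm d\sigma_i(x)\ge-\int\log\Big(1+\frac{2\delta}{|x-\zeta|}\Big)\mathrm d\mu^{(i)}(x)-\eta\log|x^*-\zeta|-C\eta.
\]
If $|x^*-\zeta|\ge\sqrt\delta$, the integral on the right is $O(\sqrt\delta)$. In all cases it is bounded in terms of $\eta$ alone, since $\mu^{(i)}$ gives a disc of radius $\tau$ mass at most $CM^2(\tau/\delta)^n$. If $|x^*-\zeta|<\sqrt\delta$ and $\delta$ is small, the term $-\eta\log|x^*-\zeta|$ exceeds this bound. So for small $\delta=\delta(\eta)\le\eta$, the right side is at least $-C\eta$. With $f$ as in Lemma \ref{lem:OneVariable}(2), we conclude that
\begin{equation}\label{eq:Jensen}
\int\log|f|\,\mathrm d\sigma_i\ge\log|f(x^*)|-C\eta N.
\end{equation}
For $i=0$ and any $x^*\in\Dbar_r$, inequality \eqref{eq:Move} gives the same bound with loss $CN(1+\kappa(\mu^{(0)}))$. If $S_0$ is not null, then $\kappa(\mu^{(0)})\le C\log(1/\mu(S_0))$.

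Since $\mu_{a^*}\to\mu$, we can assign an index to each $a_j^*$ so that $i$ is used $N\mu(S_i)+o(N)$ times, and a point with index $i\ge1$ lies in the square of $S_i$. Do the same for $b^*$. Replace the $2N$ coordinates, one at a time, by independent samples from their assigned laws $\sigma_i$. The resulting $(\tilde a,\tilde b)$ satisfies
\[
\E\log|I_N(\tilde a,\tilde b)|\ge\log|I_N(a^*,b^*)|-C\eta\log(1/\eta)N^2-o(N^2).
\]

Both $(\tilde a,\tilde b)$ and $(a,b)$ can be generated by first choosing a set $S_i$ for each coordinate, and then sampling from the conditional laws. By symmetry, the conditional expectation of $\log|I_N|$ depends only on the occupation numbers. By \eqref{eq:Move}, it changes by $O_{\eta,\delta}(N)$ when one coordinate changes sets. In both ensembles the occupation numbers are $N\mu(S_i)+o(N)$ in $L^1$, and likewise for $\nu$. The two expectations therefore differ by $o(N^2)$. Letting $\eta\to0$ proves \eqref{eq:Goal}, and with it Theorem \ref{thm:Main}. \qed

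\subsection{Consequences}\label{sec:Consequences}
For arbitrary compactly supported $\mu,\nu$, parts (1) and (2) of Theorem \ref{thm:Main} hold with
\[
\Phi(\mu,\nu)=\lim_{\epsilon\to0}\Phi(\mu^\epsilon,\nu^\epsilon).
\]
Indeed, \eqref{eq:Submean} in all $2N$ variables, part (1) and Fatou's lemma bound the growth rate of any approximating sequence by $\Phi(\mu^\epsilon,\nu^\epsilon)$, for every $\epsilon$. A diagonal choice of the sequences from Section \ref{sec:Lower} attains $\limsup_{\epsilon\to0}\Phi(\mu^\epsilon,\nu^\epsilon)$. This also shows that the limit exists.

\begin{proof}[Proof of Corollary \ref{cor:Zeros}]
The functions $u_N$ are subharmonic, are locally uniformly bounded above, and vanish at $0$. They are therefore precompact in $L^1_{\mathrm{loc}}(\C)$. By Theorem \ref{thm:Main}(3) and Fubini's theorem, almost surely $u_N\to F$ almost everywhere. This identifies every limit point, and taking Laplacians proves (1).

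For (2), let $u$ be a subharmonic limit point. Theorem \ref{thm:Main}(1) gives $u\le F$ almost everywhere, hence everywhere on $O$. The submean inequality gives $u(0)\ge0=F(0)$. By the maximum principle, $u=F$ on $O$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Disc}]
Here $F$ is radial, $\Sigma(\mu)=-\frac14$, and $\int|x|^2\mathrm d\mu=\frac12$. Apply the bound
\[
|\det(e^{Nza_ib_j})|\le N!\exp\Big(\tfrac12N|z|\sum_j(|a_j|^2+|b_j|^2)\Big)
\]
to independent samples. With \eqref{eq:HCIZ}, it gives $F(z)\le\frac12(|z|-1-\log|z|)$.

For real $z>1$, let $a$ consist of $N$ points of $\sqrt{\pi/N}\,\mathbb Z[i]$ nearest the origin, and let $b=\bar a$. The matrix with entries $\exp Nz(a_i\bar a_j-\frac12|a_i|^2-\frac12|a_j|^2)$ is the Gram matrix of normalized reproducing kernels of the Fock space with weight $e^{-|x|^2}$, at points of $\sqrt{\pi z}\,\mathbb Z[i]$. By the theorem of Seip and Wallst\'en \cite{SW}, a lattice of cell area greater than $\pi$ is interpolating for this space. So these Gram matrices are bounded below by a positive constant, and Theorem \ref{thm:Main}(1) gives the reverse inequality.

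Finally, $F=\lim\E u_N$ is a limit of radial subharmonic functions vanishing at $0$. It is thus nonnegative and nondecreasing in $|z|$. Since $F(1)\le0$, it vanishes on $\Dbar_1$. The density of zeros follows from Corollary \ref{cor:Zeros}.
\end{proof}

\end{document}
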